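\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs,enumitem,booktabs,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfZ}{\mathfrak{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CP}{\mathcal{P}}
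\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\bPsi}{\boldsymbol{\Psi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mrd}{\,\mathrm{d}}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\rhs}{\mathrm{rhs}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Renormalised Wilson loops for stochastic 3D Yang--Mills--Higgs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

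\begin{abstract}
The 3D Yang--Mills field is too singular to have holonomies, and its Wilson loops have so far been defined only after smoothing by the Yang--Mills heat flow. We remove this smoothing for the solution to the stochastic quantisation equations of Yang--Mills--Higgs on the torus, up to its lifetime. For every compact connected structure group, every irreducible representation and loops of any length, an explicit perimeter renormalisation makes the correlation functions converge to non-trivial limits. After averaging over a finite-dimensional family of loops, the renormalised Wilson loops converge in probability to gauge invariant random variables. We also derive Coulomb's law at short distances, which gives the sharp threshold for $L^2$ convergence of Polyakov loops. The proof combines a multiscale estimate for short arcs with a locality estimate for singular stochastic PDEs.
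\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The basic observables of a gauge theory are its Wilson loops. We construct them here for the 3D stochastic quantisation equation of Yang--Mills--Higgs (SYMH). Leaving out the Higgs field for the moment, this equation is
\begin{equation}\label{eq:SYM}
\partial_t A_i=\Delta A_i+[A_j,2\partial_jA_i-\partial_iA_j+[A_j,A_i]]+(C^\eps A)_i+\xi^\eps_i\;,
\end{equation}
where $A$ is a $1$-form on $\T^3$ with values in the Lie algebra of a compact group, $\xi^\eps$ is a mollified white noise, and $C^\eps$ is a counterterm. Chandra, Chevyrev, Hairer and Shen \cite{CCHS3} proved that the solutions converge locally in time as $\eps\downarrow0$, and that the limit is gauge covariant for a suitable $C^\eps$. Chevyrev and Shen \cite{CS} proved that this choice is unique.

At a fixed time, the limit $A_t$ is as rough as the Gaussian free field, whose covariance is not integrable along a curve. Its holonomies are therefore undefined. The observables used in \cite{CC23,CC24,CCHS3,CS} are instead the regularised Wilson loops $W^s_{\ell,\rho}(A_t)$: one runs the Yang--Mills (YM) heat flow for a time $s>0$, and then takes the trace, in a representation $\rho$, of the holonomy along a loop $\ell$. These observables depend on an artificial length $\sqrt s$. The question is whether anything survives as $s\downarrow0$.

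We show that the answer is yes. If $c_\rho$ is the Casimir of $\rho$ and $|\ell|$ is the length of $\ell$, then
\begin{equation}\label{eq:ren}
\W^s_{\ell,\rho}(A_t)=s^{-c_\rho|\ell|/(16\pi)}\,W^s_{\ell,\rho}(A_t)
\end{equation}
has a non-trivial limit in two senses. For fixed loops, its correlation functions converge (Theorem~\ref{thm:corr}). After averaging over $\ell$, it converges in probability (Theorem~\ref{thm:smear}). We make no smallness assumption on the coupling, the time or the loops. In particular, the exponent in \eqref{eq:ren} can be arbitrarily large, so the proof has to exhibit cancellations of arbitrarily high polynomial order in a non-Gaussian field.

\medskip
\noindent\textbf{Motivation and related results.}
That Wilson loops are multiplicatively renormalisable was argued in perturbation theory in \cite{Pol80,DV80,BNS81}. Expectations of renormalised loops are the objects in terms of which axioms for gauge theories were formulated \cite{Sei82}, and the subtraction of a perimeter term is part of the continuum limit problem as posed in \cite{Cha19}. To our knowledge, no non-perturbative result of this kind was available for a non-Abelian theory above two dimensions.

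In 2D no renormalisation is needed, and Wilson loops are continuous functions on the state space \cite{CCHS2,BCHZ}. In 3D, smoothing by the heat flow goes back to \cite{NN06,Lus10,CG13}; see \cite[Sec.~9]{CSh} for an overview. The analysis in \cite{CS} lets $s$ tend to zero, but only as a small power of a short time $t$, in which regime the prefactor in \eqref{eq:ren} plays no role.

For $G=\mathrm U(1)$ and no Higgs field, $A$ is Gaussian, and its integrals along parallel lines form a log-correlated field in the two transverse directions. Then \eqref{eq:ren} is an imaginary multiplicative chaos \cite{LRV,JSW}. Our results can be read as a non-Abelian and non-Gaussian version of that theory. A different non-Abelian chaos, a matrix-valued measure on the circle, was recently introduced in \cite{Bav}.

\subsection{Background and setup}\label{sec:setup}

Let $G$ be a compact connected Lie group. We fix an $\mathrm{Ad}$-invariant inner product on its Lie algebra $\mfg$, which plays the role of the coupling constant, and an orthonormal basis $(e_l)$. Let $\mathbf V$ be a finite-dimensional orthogonal representation of $G$, possibly $\{0\}$. On $\T^3=\R^3/\Z^3$ we consider the system
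\begin{align*}
\partial_tA_i&=\Delta A_i+[A_j,2\partial_jA_i-\partial_iA_j+[A_j,A_i]]-\mathbf B((\partial_i\Phi+A_i\Phi)\otimes\Phi)+(C^\eps_AA)_i+\xi^\eps_i\;,\\
\partial_t\Phi&=\Delta\Phi+2A_j\partial_j\Phi+A_j^2\Phi-|\Phi|^2\Phi+C^\eps_\Phi\Phi+\xi^\eps_{\mathrm H}\;,
\end{align*}
where $\langle\mathbf B(v\otimes v'),h\rangle=\langle v,hv'\rangle$ for $h\in\mfg$. With $X=(A,\Phi)$, we abbreviate it as
\begin{equation}\label{eq:SYMH}
\partial_tX=\Delta X+X\partial X+X^3+C^\eps X+\xi^\eps\;.
\end{equation}
Here $\xi$ is a standard $(\mfg^3\oplus\mathbf V)$-valued white noise on $\R\times\T^3$, and $C^\eps=C^\eps_{\mathrm{BPHZ}}+\mathring C$. Our results hold for every $\mathring C$, in particular for the gauge covariant one.

Let $X_0$ be a random element, independent of $\xi$, of the state space $\CS$ of \cite{CCHS3}. By \cite[Thm.~1.7]{CCHS3}, the solutions to \eqref{eq:SYMH} converge in probability to a process $X=(A,\Phi)$ with values in $\CS$, defined up to a lifetime $T^*>0$. It is adapted to the filtration $\sA_t=\sigma(X_0,\xi|_{(-\infty,t]\times\T^3})$. We work on the time interval $[0,2]$, an arbitrary choice, and we set all observables of $A_t$ to zero when $t\ge T^*$.

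Writing $P_t=e^{t\Delta}$, we decompose
\begin{equation}\label{eq:decomp}
X=\Psi+Y+R\;,\qquad \Psi_t=\int_{-1}^tP_{t-r}\xi_r\mrd r\;,\qquad Y_t=\int_{-1}^tP_{t-r}(\Psi\partial\Psi)_r\mrd r\;.
\end{equation}
The remainder $R$ is locally H\"older continuous on $(0,T^*)\times\T^3$ for every exponent below $\frac12$. We set $\sr_t=|R_t|_{\CC^{1/4}}$ for $0<t<T^*$, and $\sr_t=\infty$ otherwise.

\begin{definition}[Wilson loops]
Let $\CF_sB$ denote the solution at time $s$ to the DeTurck--YM heat flow, i.e.\ to \eqref{eq:SYM} without its last two terms, started from $B$. If $B$ is the YM component of an element of $\CS$, then $\CF_sB$ exists and is smooth for small $s>0$, and its gauge orbit depends only on that of $B$ \cite[Sec.~2]{CCHS3}. Modulo gauge, the flow extends to all $s>0$ \cite{Rad}.

A \emph{loop} is a closed piecewise $\CC^2$ curve $\ell$ in $\T^3$. For an irreducible unitary representation $\rho$ of $G$, define $c_\rho\ge0$ by $\sum_l\rho(e_l)^2=-c_\rho$, and set
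\[
\lambda_\rho=\frac{c_\rho}{16\pi}\;,\qquad W^s_{\ell,\rho}(B)=\Tr\rho\big(\hol(\CF_sB,\ell)\big)\;,\qquad \W^s_{\ell,\rho}=s^{-\lambda_\rho|\ell|}W^s_{\ell,\rho}\;.
\]
For a finite collection $\bl=(\ell_i,\rho_i)_{i\le n}$, we write $W^s_{\bl}$ and $\W^s_{\bl}$ for the corresponding products, and
\[
\Lambda=\Lambda(\bl)=\sum_i\lambda_{\rho_i}|\ell_i|\;.
\]
\end{definition}

Since $G$ is connected, $c_\rho>0$ unless $\rho$ is trivial. The renormalisation \eqref{eq:ren} cannot be correct for loops which run along each other, so we exclude these.

\begin{definition}[Transverse loops]\label{def:trans}
An \emph{arc} is a unit speed $\CC^2$ curve $\gamma$ of length at most $\frac14$ such that $|\dot\gamma(a)-\dot\gamma(b)|\le\frac12$ for all $a,b$. The \emph{overlap} of a finite family of arcs is
\[
\omega(\eta)=\sum_{\alpha\neq\alpha'}\big|\{a:\dist(\gamma_\alpha(a),\gamma_{\alpha'})\le\eta\}\big|\;.
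\]
We call $\bl$ \emph{transverse} if its loops can be cut into finitely many arcs with $\omega(\eta)=O(\eta^\theta)$ for some $\theta>0$.
\end{definition}

Disjoint embedded $\CC^2$ loops are transverse, as are disjoint rectangles. Finitely many corners and transversal crossings are allowed.

\subsection{Main results}\label{sec:main}

Fix $t\in(0,1]$. With a small constant $\zeta>0$ specified in Notation~\ref{not:M}, define
\begin{equation}\label{eq:Omega}
\Omega_k=\{\sr_{t-2^{-j}}\le2^{\zeta j}\text{ for all }j\ge k\}\;.
\end{equation}
These events do not depend on the loops, and they increase to $\{t<T^*\}$ up to a null set (Lemma~\ref{lem:Omega}). Their purpose is to discard paths which are about to blow up. We say that a limit as $s\downarrow0$ holds \emph{at a polynomial rate} if the error is $O(s^b)$ for some $b>0$.

\begin{theorem}[Correlation functions]\label{thm:corr}
Let $\bl$ be transverse and $k\ge1$.
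\begin{enumerate}[label=(\roman*)]
\item For every $\delta>0$ and every bounded $\sA_{t-\delta}$-measurable $\Theta$, the limit
\[
\langle\W_{\bl},\Theta\rangle_k=\lim_{s\downarrow0}\E\big[\Theta\one_{\Omega_k}\W^s_{\bl}(A_t)\big]
\]
exists, at a polynomial rate.
\item If $\P[\Omega_k]>0$, then, as $\delta\downarrow0$,
\[
\sup\big\{|\langle\W_{\bl},\Theta\rangle_k|:\Theta\text{ is $\sA_{t-\delta}$-measurable},\ |\Theta|\le1\big\}\asymp\delta^{-\Lambda(\bl)}\;.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By (ii), the limit is non-zero, so the exponent in \eqref{eq:ren} is the only possible one. It also follows that, for $\Lambda>0$, the limit is not represented by an integrable random variable. By (i) and the Peter--Weyl theorem, the conjugacy classes of the holonomies of $\CF_sA_t$ along transverse loops converge in law, given $t<T^*$, to those of independent Haar distributed elements. Without renormalisation, they therefore retain no information in law.
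\end{remark}

To obtain random variables, we average over loops. Let $\mathcal T_m$ be the space of $\R^3$-valued trigonometric polynomials on $\R/\Z$ of degree at most $m$. For $\ell\in\CC^2(\R/\Z,\T^3)$, let $U\subset\mathcal T_m$ be the open set of those $y$ for which $\ell+y$ is an embedding of length less than a given $L>0$.

\begin{theorem}[Averaged Wilson loops]\label{thm:smear}
Let $p\ge2$ be an even integer and suppose that $p\lambda_\rho L\le2m+1$. Let $\varphi$ be bounded and measurable, with compact support in $U$. Then, for every $k$,
\[
\W^s(\varphi)=\int_U\varphi(y)\,\W^s_{\ell+y,\rho}(A_t)\mrd y
\]
converges in $L^p(\Omega_k)$ as $s\downarrow0$, at a polynomial rate. In particular, on $\{t<T^*\}$, it converges in probability, and almost surely along $s=2^{-j}$.

If $\rho$ is non-trivial and $\P[\Omega_k]>0$, then every non-empty open subset of $U$ supports a $\varphi$ for which the limit $\W(\varphi)$ is not almost surely constant on $\Omega_k$.
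\end{theorem}

\begin{remark}
Loops of any length are covered by taking $m$ large. The random variable $\W(\varphi)$ does not depend on $k$, and it is a function of the gauge orbit of $A_t$ alone, since each $\W^s(\varphi)$ is.
\end{remark}

Our third result concerns the Polyakov loops $\ell_x(a)=(a,x)$, where $a\in\R/\Z$ and $x\in\T^2$. Recall that
\begin{equation}\label{eq:Ein}
\Ein(w)=\int_0^w\frac{1-e^{-r}}r\mrd r=\log w+\gamma_{\mathrm E}+O(e^{-w})\qquad\text{for }w\ge1\;,
\end{equation}
where $\gamma_{\mathrm E}$ is Euler's constant.

\begin{theorem}[Coulomb's law]\label{thm:Coulomb}
Write $\lambda=\lambda_\rho$ and $d=|x-x'|$. There exists $b>0$ such that, for every $k$ and uniformly over small $s>0$ and $d\ge0$,
\begin{equation}\label{eq:Coulomb}
\E\Big[\one_{\Omega_k}\W^s_{\ell_x,\rho}(A_t)\overline{\W^s_{\ell_{x'},\rho}(A_t)}\Big]=s^{-2\lambda}e^{-2\lambda\Ein(d^2/8s)}\Big\{\P[\Omega_k]+O\big((s+d^2)^b\big)\Big\}\;.
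\end{equation}
For small $d>0$, the limit as $s\downarrow0$ is thus $(e^{\gamma_{\mathrm E}}d^2/8)^{-2\lambda}\{\P[\Omega_k]+O(d^{2b})\}$.

If $\P[\Omega_k]>0$ and $0\le\varphi\in L^\infty(\T^2)$ is non-zero, then $\int\varphi(x)\W^s_{\ell_x,\rho}(A_t)\mrd x$ converges in $L^2(\Omega_k)$ when $c_\rho<8\pi$, and its norm tends to infinity when $c_\rho\ge8\pi$.
\end{theorem}

In physical terms, the potential between two opposite static charges at a small distance $d$ is $\frac{c_\rho}{4\pi}\log d$ up to a constant. The last statement shows that the condition in Theorem~\ref{thm:smear} is sharp for $m=0$ and $p=2$, for every group and representation.

The theorems above are unconditional statements about the dynamic. We do not construct the 3D YMH measure. Our estimates do, however, apply to any invariant measure with moderate tails.

\begin{corollary}\label{cor:inv}
Let $\mu$ be the law of $X_0$, and suppose that, for small $t'>0$,
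\begin{enumerate}[label=(\alph*)]
\item $\P[\sr_{t'}>1/t']=O(t'^N)$ for every $N$;
\item $|\E[f(X_{t'})\one_{t'<T^*}]-\mu(f)|\le|f|_\infty\P[T^*\le t']$ for all bounded measurable gauge invariant $f$.
\end{enumerate}
Then $\lim_{s\downarrow0}\int\W^s_{\bl}\mrd\mu$ exists for every transverse $\bl$, at a polynomial rate.
\end{corollary}

Condition (b) expresses invariance modulo gauge, whichever way the process is continued after $T^*$. Condition (a) is a tail bound: for initial data with the regularity of the free field, the typical size of $\sr_{t'}$ is about $t'^{-3/8}$.

Several natural questions remain.
\begin{enumerate}
\item Do the random variables $\W(\varphi)$ determine the gauge orbit of $A_t$?
\item For $c_\rho\ge8\pi$, the Abelian case suggests that Polyakov loops converge in law to a white noise under a different normalisation.
\item Can the lattice spacing replace $\sqrt s$, so that the Wilson loops of the lattice dynamic converge without any smoothing?
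\end{enumerate}

\subsection{Idea of proof}

The main step is to compare $\CF_\sigma A_{T-\sigma}$ for nearby values of $\sigma$ at fixed $T$. Decreasing $\sigma$ trades a piece of the deterministic flow for a piece of the stochastic one, and to leading order this adds an independent Gaussian field at scale $\sqrt\sigma$. Integrating out such fields one scale at a time is in the spirit of Polchinski's renormalisation group \cite{Pol84}. The difficulty is that the errors are only a small power of the scale, while the quantity to be computed is of order $s^\Lambda$. We proceed as follows.

\begin{enumerate}
\item In Sections~\ref{sec:SPDE} and~\ref{sec:flow}, we prove that SYMH and the YM heat flow are local at short times. Changing the noise in one region during a time $\delta$ changes the field at a fixed distance from that region by $O(\delta^N)$, for every $N$.
\item In Section~\ref{sec:hol}, we estimate holonomies of Gaussian fields and their perturbations. As in \cite{CS}, the quadratic correction is not small pointwise, but its line integrals are.
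\item In Section~\ref{sec:short}, we show that integrating out the noise between times $T-\tau$ and $T-\tau/2$ multiplies a holonomy by $2^{-\lambda_\rho|\ell|}$, up to an error $\tau^\beta$. These errors are harmless if $\lambda_\rho|\ell|<\beta$, which settles the case of short arcs.
\item In Section~\ref{sec:long}, we cut long loops along a grid of small cubes and condition on the noise near the faces. By locality, the pieces in different cubes become independent up to negligible errors, so their decay rates add up. We lose a small power of $s$ near the faces, and recover it from the cancellation in one distinguished cube.
\item In Section~\ref{sec:finish}, we deduce the main results.
\end{enumerate}

\subsection{Notation}

We fix $\kappa=10^{-3}$. We write $p_t$ for the kernel of $P_t$, and $(\CP\star f)_t=\int_0^tP_{t-r}f_r\mrd r$. For $S\subset\T^3$, we let $S^\eta$ be its open $\eta$-neighbourhood. The norm of $L^p(\P)$ is $\|\cdot\|_p$, and matrices carry the operator norm. For $f\colon(0,\delta]\times\T^3\to\mfg^3$ and $\nu\in\R$, set
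\[
|f|_{(\nu)}=\sup_{0<s\le\delta}s^\nu\big(|f_s|_\infty+s^{1/2}|\nabla f_s|_\infty\big)\;,
\]
where $\delta\le1$ is clear from the context. A subscript $S$ on a norm restricts the space variable to $S$. The letter $N$ denotes an arbitrarily large exponent, on which proportionality constants may depend. From Section~\ref{sec:flow} on, $\Psi$, $Y$ and $R$ stand for the $\mfg^3$-components of the fields in \eqref{eq:decomp} whenever they are used as $1$-forms.

\section{Short-time estimates for SPDEs}\label{sec:SPDE}

\subsection{Modelled distributions}

We recall what we need from \cite[Sec.~5]{CCHS3}; see also \cite[Sec.~2.1]{CS}. We use the regularity structure from there, with the noise symbol $\Xi$ of degree $-\frac52-\kappa$. Let $Z$ be the limiting renormalised model, $\CR$ its reconstruction operator, and $\CI$ and $\CP$ the abstract integration map and the lift of the heat kernel. Set $F(\CX)=\CX\partial\CX+\CX^3+\mathring C\CX$.

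The solution is $X=\CR\CX$, where $\CX$ belongs locally to $\sD^{3/2+2\kappa}$ on $(0,T^*)\times\T^3$, and $T^*$ is maximal with this property. It satisfies
\begin{equation}\label{eq:local}
\CX-\CI(\Xi+F(\CX))\text{ is polynomial-valued}\;,\qquad(\partial_t-\Delta)X=\xi+\CR F(\CX)\;.
\end{equation}
The fields $\Psi$ and $Y$ have lifts $\bPsi,\CY\in\sD^{3/2+2\kappa}$ on $[0,2]\times\T^3$, obtained by integrating $\Xi$ and $\bPsi\partial\bPsi$ from time $-1$. The difference $\CV=\CX-\bPsi-\CY$ is function-like, and its non-polynomial components have degree at least $\frac12-3\kappa$.

Let $B\partial B$ denote the quadratic term of the YM heat flow, and define
\[
\sy^t_s=\int_0^sP_{s-r}\big(P_r\Psi_t\,\partial P_r\Psi_t\big)\mrd r
\]
using the $\mfg^3$-component of $\Psi$. Then $\sy^t_s\to0$ in $\CC^{-1}$ as $s\downarrow0$, and the random variable
\[
\mfZ=2+\|Z\|+|\bPsi|_{\sD^{3/2+2\kappa}}+|\CY|_{\sD^{3/2+2\kappa}}+\sup_{t\in[0,2]}\big(|\Psi_t|_{\CC^{-1/2-\kappa}}+|Y_t|_{\CC^{-2\kappa}}+|\sy^t|_{(\kappa)}\big)
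\]
has moments of all orders, where the model norm is taken over $[-2,3]\times\T^3$. For $Z$, $\Psi$ and $Y$, see \cite[Sec.~5]{CCHS3}, in particular Lemma~5.18 there. For $\sy$, see \cite[Cor.~5.3]{CS} together with the bounds on the quadratic term in \cite[Sec.~3.2]{CS}.

The model is built from a truncation $K$ of the heat kernel. We need the standard fact that the truncation is immaterial.

\begin{lemma}\label{lem:K}
Without changing $X$ or $T^*$, one can take $K$ to be supported in an arbitrarily small ball.
\end{lemma}

\begin{proof}
Let $K_0$ be the truncation used in \cite{CCHS3} and $g_\eps$ its BPHZ character. Let $K=K_0+K_1$ be another truncation, so that $K_1$ is smooth and compactly supported. Let $Z^\eps$ be the canonical $K$-lift of $\xi^\eps$ renormalised by $g_\eps$. The renormalised equation depends only on the character \cite{BCCH}, so $Z^\eps$ gives \eqref{eq:SYMH} with the same $C^\eps$. It remains to show that $Z^\eps$ converges with all moments.

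Enlarge the structure by allowing each kernel edge to be replaced by an edge of degree $10$ representing $K_1$. Trees with such an edge have positive degree. The BPHZ character of the enlarged structure is thus still $g_\eps$, and its BPHZ models converge by \cite{CH16}. Expanding each edge as $K_0+K_1$ writes every non-recentred process $\boldsymbol\Pi^\eps\tau$ of $Z^\eps$ as a finite sum of such processes for the enlarged structure. Hence $\E\boldsymbol\Pi^\eps\tau(0)$ converges for every $\tau$. The character which maps $Z^\eps$ to the BPHZ model for $K$ is a polynomial in these expectations \cite[Sec.~6]{BHZ}, so it converges too. Since the BPHZ model for $K$ converges and the renormalisation group acts continuously, so does $Z^\eps$.
\end{proof}

Only $\mfZ$ and the proportionality constants below depend on $K$. Exponents do not.

Let $u\in(0,1]$ and $\delta\le1$. On $(u,u+\delta]\times\T^3$, with singular hyperplane $\{t=u\}$, write $|\cdot|_\sol$ for the norm of $\sD^{3/2+2\kappa,1/4}$ and $|\cdot|_\rhs$ for that of $\sD^{\kappa,-3/2-3\kappa}_{-3/2-3\kappa}$. Suppose that $\mfZ\le M$. The multiplication bounds and the short-time Schauder estimate \cite[Sec.~6.2 and Thm.~7.1]{Hai14} give, for a fixed $C>0$,
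\begin{equation}\label{eq:Schauder}
|F(\CX_1)-F(\CX_2)|_\rhs\lesssim M^C|\CX_1-\CX_2|_\sol\;,\qquad|\CP\one_{>u}f|_\sol\lesssim M^C\delta^{1/10}|f|_\rhs\;.
\end{equation}
The first bound holds if $|\CX_i|_\sol\lesssim M$ and $\CX_1-\CX_2$ is function-like, and it holds equally on any spatial subset. The exponent in the second comes from $\frac12(-\frac32-3\kappa+2-\frac14)>\frac1{10}$.

In Sections~\ref{sec:SPDE} and~\ref{sec:flow}, $q\ge1/\kappa$ is a sufficiently large fixed exponent, and $M$ is sufficiently large.

\begin{lemma}\label{lem:restart}
Suppose that $\sr_u\vee\mfZ\le M$ and $\delta\le M^{-q}$. Then $T^*>u+\delta$ and $|\CV|_\sol\lesssim M$. Moreover, for $t,t'\in[u,u+\delta]$,
\[
\sr_t\le\sr_u+1\;,\qquad|R_t-R_{t'}|_\infty\lesssim M|t-t'|^{1/8}\;.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:local},
\[
\CV=P_{\cdot-u}R_u+\CP\one_{>u}\big\{F(\bPsi+\CY+\CV)-\bPsi\partial\bPsi\big\}\;.
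\]
We have $|P_{\cdot-u}R_u|_\sol\lesssim M$. Also $|F(\bPsi+\CY)-\bPsi\partial\bPsi|_\rhs\lesssim M^C$, because the only term of degree below $-\frac32-3\kappa$ has been subtracted. By \eqref{eq:Schauder}, the right-hand side is a contraction on a ball of radius of order $M$. This proves the first two claims. For $q$ large, the reconstruction of the integral term has parabolic $\CC^{1/4}$ norm at most $1$. The last two claims follow, since $P_t$ is a contraction on $\CC^{1/4}$ and $|(P_t-P_{t'})R_u|_\infty\lesssim\sr_u|t-t'|^{1/8}$.
\end{proof}

\subsection{Locality}

\begin{lemma}\label{lem:caloric}
Let $0<\eta''<\eta'$ and $H\in\CC([0,\delta],\CC^{-1})$. Suppose that $H_0=0$ on $S^{\eta'}$ and $(\partial_t-\Delta)H=0$ on $(0,\delta)\times S^{\eta'}$. Then every derivative of $H$ is bounded on $[0,\delta]\times S^{\eta''}$ by a multiple of $\delta^N\sup_t|H_t|_{\CC^{-1}}$, uniformly in $S$.
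\end{lemma}

\begin{proof}
Take a smooth $\chi$ supported in $S^{\eta'}$ and equal to $1$ on $S^{(\eta'+\eta'')/2}$. Then $\chi H=-\CP\star(2\nabla\chi\cdot\nabla H+H\Delta\chi)$. The source is bounded in $\CC^{-2}$ and is supported at distance at least $(\eta'-\eta'')/2$ from $S^{\eta''}$. At this distance, all derivatives of $p_t$ are $O(t^N)$.
\end{proof}

Fix $\eta>0$ and $S\subset\T^3$. Let $\bar\xi$ be a second white noise, independent of $X_0$, such that
\begin{equation}\label{eq:agree}
\bar\xi=\xi\quad\text{on }(-\infty,u]\times\T^3\text{ and on }\R\times S^{2\eta}\;.
\end{equation}
A bar marks objects built from $\bar\xi$ and the same $X_0$. In particular, $\bar R_u=R_u$. The values of a model near a point depend only on the noise within a bounded multiple of the range of $K$. By Lemma~\ref{lem:K}, we can thus choose $K$, depending only on $\eta$, so that $Z$ and $\bar Z$ agree over $\R\times S^\eta$.

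\begin{lemma}\label{lem:locX}
Suppose that $\sr_u\vee\mfZ\vee\bar\mfZ\le M$ and $\delta\le M^{-q}$. Then, uniformly in $S$, $u$ and $M$,
\[
\sup_{t\in[u,u+\delta]}|X_t-\bar X_t|_{\infty;S^{\eta/2}}\lesssim\delta^N\;.
\]
\end{lemma}

\begin{proof}
Over $S^\eta$, both $\CU=\CX-\bar\CX$ and $\CG=F(\CX)-F(\bar\CX)$ are modelled distributions for $Z$. The components of negative degree in $\CX$ and $\bar\CX$ have the same constant coefficients, so $\CU$ is function-like. By Lemma~\ref{lem:restart}, $|\CU|_{\sol;S^\eta}\lesssim M$. We claim that, for $\eta/2\le\eta''<\eta'\le\eta$,
\begin{equation}\label{eq:iterate}
|\CU|_{\sol;S^{\eta''}}\lesssim\delta^{1/20}|\CU|_{\sol;S^{\eta'}}+\delta^N\;.
\end{equation}
Applying this along a sufficiently long finite sequence of radii proves the lemma.

Let $\chi$ be as in the previous proof, lifted to the polynomial sector. Extended by zero, $\chi\CG$ is a modelled distribution for $Z$ over all of $\T^3$. By \eqref{eq:Schauder} and $M\le\delta^{-1/q}$, the modelled distribution $\CU_1=\CP\one_{>u}(\chi\CG)$ satisfies
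\[
|\CU_1|_\sol\lesssim\delta^{1/20}|\CU|_{\sol;S^{\eta'}}
\]
for $q$ large. Now consider the region where $\chi=1$. There, by the first part of \eqref{eq:local}, $\CU-\CU_1$ is polynomial-valued. It is therefore the Taylor jet of its reconstruction $H=X-\bar X-\CR\CU_1$. By the second part of \eqref{eq:local}, \eqref{eq:agree} and the locality of $\CR$, the distribution $H$ solves the heat equation in this region. It vanishes at time $u$, and $\sup_t|H_t|_{\CC^{-1}}$ is bounded by a fixed power of $M$. Lemma~\ref{lem:caloric}, applied with a radius slightly larger than $\eta''$, gives $|\CU-\CU_1|_{\sol;S^{\eta''}}\lesssim\delta^N$. This proves \eqref{eq:iterate}.
\end{proof}

\section{Short-time estimates for the YM heat flow}\label{sec:flow}

The first lemma is a variant of the expansion in \cite[Sec.~3.2]{CS}.

\begin{lemma}\label{lem:flow}
Let $t\in(0,2]$ and suppose that $\sr_t\le2M$ and $\mfZ\le M$. Then $\CF_sA_t$ exists for $s\le M^{-q}$, and on this interval
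\[
\CF_sA_t=P_sA_t+\sy^t_s+\mathsf e_s\;,\qquad|\mathsf e|_{(-1/5)}\le1\;,\qquad|\CF_\cdot A_t|_{(1/4+\kappa)}\lesssim M\;.
\]
\end{lemma}

\begin{proof}
Write $B=\psi+w$, where $\psi_s=P_s\Psi_t$ and $w_s=P_s(Y_t+R_t)+\sy^t_s+\mathsf e_s$. The equation for the flow becomes
\[
\mathsf e=\CP\star\{\psi\partial w+w\partial\psi+w\partial w+B^3\}\;.
\]
If $|\mathsf e|_{(-1/5)}\le1$, then $|\psi|_{(1/4+\kappa)}+|w|_{(\kappa)}\lesssim M$, and the bracket at time $s$ is bounded by a multiple of $M^3s^{-3/4-3\kappa}$. The right-hand side thus has $(-1/5)$-norm of order $M^3M^{-q(1/20-3\kappa)}$, and its Lipschitz constant is bounded in the same way. For $q$ large, it is a contraction on the unit ball. By uniqueness in \cite[Prop.~2.9]{CCHS3}, its fixed point gives $\CF_sA_t$.
\end{proof}

\begin{lemma}\label{lem:locF}
In the setting of Lemma~\ref{lem:locX}, for $t\in[u,u+\delta]$ and $0<s\le\delta$,
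\[
|\CF_sA_t-\CF_s\bar A_t|_{\infty;S}\lesssim s^{-\kappa}\delta^N\;.
\]
\end{lemma}

\begin{proof}
Let $f_s=\CF_sA_t-\CF_s\bar A_t$, so that $f_0=A_t-\bar A_t$. Then $|f_0|_{\CC^{-1}}\lesssim M$, and $|f_0|_{\infty;S^{\eta/2}}\lesssim\delta^N$ by Lemma~\ref{lem:locX}. Together with Lemma~\ref{lem:flow}, this gives $|f|_{(\kappa);S^{\eta/4}}\lesssim M$.

Let $\eta/8\le\eta''<\eta'\le\eta/4$, and take $\chi$ as before. By Lemma~\ref{lem:flow}, the function $g=(\partial_s-\Delta)f$ satisfies
\[
|g_s|_{\infty;S^{\eta'}}\lesssim M^2s^{-3/4-2\kappa}|f|_{(\kappa);S^{\eta'}}\;,\qquad\text{hence}\qquad|\CP\star(\chi g)|_{(\kappa)}\lesssim\delta^{1/20}|f|_{(\kappa);S^{\eta'}}\;.
\]
We also have $|P(\chi f_0)|_{(\kappa)}\lesssim\delta^N$. Lemma~\ref{lem:caloric} applies to $f-P(\chi f_0)-\CP\star(\chi g)$ in the region where $\chi=1$. Therefore $|f|_{(\kappa);S^{\eta''}}\lesssim\delta^{1/20}|f|_{(\kappa);S^{\eta'}}+\delta^N$, and we iterate as before.
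\end{proof}

\section{Estimates on holonomies}\label{sec:hol}

For an interval $J=[a_0,a_1]$ and a continuous matrix-valued function $\mathbf b$, let $\hol_J(\mathbf b)=y(a_1)$, where $\dot y=y\mathbf b$ and $y(a_0)=1$. We call $\mathbf b$ \emph{dissipative} if $\mathbf b+\mathbf b^*\le0$, in which case $|\hol_J(\mathbf b)|\le1$. Duhamel's formula reads
\begin{equation}\label{eq:Duhamel}
\hol_J(\mathbf b+f)-\hol_J(\mathbf b)=\int_J\hol_{[a_0,a]}(\mathbf b+f)\,f(a)\,\hol_{[a,a_1]}(\mathbf b)\mrd a\;.
\end{equation}
If $\mathbf b$ and $\mathbf b+f$ are dissipative, the right-hand side is at most $|J||f|_\infty$.

Given an arc $\gamma$ and a representation $\rho$, we identify a $1$-form $B$ with the skew-Hermitian function $a\mapsto\rho(B_i(\gamma(a)))\dot\gamma_i(a)$. We write $\hol_\gamma(B)$ for the holonomy along the whole arc. By \eqref{eq:Duhamel}, this is a smooth function of $B$, whose derivatives are obtained by inserting the direction of differentiation along the arc. Since $|\gamma(a)-\gamma(b)|\ge\frac12|a-b|$, we have
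\begin{equation}\label{eq:line}
\sup_x\int_\gamma p_r(x-\gamma(a))\mrd a\lesssim r^{-1}\qquad\text{for }0<r\le6\;.
\end{equation}

The following is a probabilistic form of Young's estimate.

\begin{lemma}\label{lem:Young}
Let $\tau\in(0,1]$. Let $\mathbf b$ and $\mathbf b+f$ be random dissipative functions on an interval $I$ with $|I|\le1$. Suppose that, for all $p<\infty$ and all intervals $J\subset I$,
\[
\|\hol_J(\mathbf b)-1\|_p\lesssim\tau^{-\kappa}|J|^{1/2}\;,\qquad\big\||f|_\infty\big\|_p\lesssim\tau^{-\kappa}\;,\qquad\Big\|\int_Jf\Big\|_p\lesssim\tau^{1/4}|J|^{1/2}\;.
\]
Then $\|\hol_I(\mathbf b+f)-\hol_I(\mathbf b)\|_p\lesssim\tau^{1/10}$ for all $p<\infty$.
\end{lemma}

\begin{proof}
The first bound also holds for $\mathbf b+f$. Replacing both holonomies in \eqref{eq:Duhamel} by $1$ therefore gives
\[
\|\hol_J(\mathbf b+f)-\hol_J(\mathbf b)\|_p\lesssim\tau^{1/4}|J|^{1/2}+\tau^{-2\kappa}|J|^{3/2}\;.
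\]
Cut $I$ into $\lceil\tau^{-1/4}\rceil$ equal intervals. As all holonomies are contractions, the errors add up to a multiple of $\tau^{1/8-2\kappa}$.
\end{proof}

We now verify these hypotheses for the fields of interest. Let $T\in(0,2]$, and let $J$ be a subinterval of an arc. If $g$ is a deterministic function on $\T^3$ with $|g|\le1$, then the noise $P_r(g\xi)$ has spatial covariance
\begin{equation}\label{eq:cov}
C^g_r(x,x')=\int p_r(x-z)g(z)^2p_r(x'-z)\mrd z\;,\qquad0\le C^g_r(x,x')\le p_{2r}(x-x')\;.
\end{equation}

\begin{lemma}\label{lem:Holder}
Let $\sigma\in(0,\frac12]$ and $\psi=\int_{-1}^{T-\sigma}P_{T-r}(g_r\xi_r)\mrd r$, where $g$ is deterministic with $|g|\le1$. Then $\|\hol_J(\psi)-1\|_p\lesssim(|J|\log(1/\sigma))^{1/2}$.
\end{lemma}

\begin{proof}
As a function of the upper limit of integration $r$, the field $\psi$ is a continuous martingale with values in smooth functions. Apply It\^o's formula to $\hol_J$. By \eqref{eq:line} and \eqref{eq:cov}, the drift and the rate of quadratic variation are both bounded by a multiple of
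\[
\int_J\int_Jp_{2(T-r)}(\gamma(a)-\gamma(b))\mrd a\mrd b\lesssim\frac{|J|}{T-r}\;.
\]
The Burkholder--Davis--Gundy inequality gives the bound $w^{1/2}+w$ with $w=|J|\log(1/\sigma)$. We can drop the second term because $|\hol_J(\psi)-1|\le2$.
\end{proof}

\begin{lemma}\label{lem:chaos}
Let $0<\tau'\le\tau\le T\wedge1$, and let $f$ be either $P_{\tau'}Y_{T-\tau'}-P_\tau Y_{T-\tau}$ or $\sy^{T-\tau}_\tau$. Then $\|\int_Jf\|_p\lesssim\tau^{1/4}|J|^{1/2}$.
\end{lemma}

\begin{proof}
In both cases $f=\int_IP_r(\psi_r\partial\psi_r)\mrd r$ for an interval $I\subset[0,\tau]$, where $\psi_r=\Psi_{T-r}$ or $\psi_r=P_{\tau-r}\Psi_{T-\tau}$. The covariance of $\psi_r(x)$ and $\psi_{r'}(0)$ is $\frac12\int p_w(x)\mrd w$ over a subinterval of $[|r-r'|,6]$. It is even in $x$, and its spatial derivatives of order $j\le2$ are bounded by a multiple of $(|r-r'|^{1/2}+|x|)^{-1-j}$. By Wick's formula, $\psi\partial\psi$ is centred, and its covariance is bounded by a multiple of $(|r-r'|^{1/2}+|x|)^{-4}$. The integral of this kernel in $x$ is of order $|r-r'|^{-1/2}$.

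Set $h_r=\int_Jp_r(\gamma(a)-\cdot)\mrd a$. By \eqref{eq:line}, $|h_r|_{L^2}^2\lesssim|J|/r$. Young's convolution inequality then gives
\[
\E\Big|\int_Jf\Big|^2\lesssim\int_0^\tau\!\!\int_0^\tau\frac{|h_r|_{L^2}|h_{r'}|_{L^2}}{|r-r'|^{1/2}}\mrd r\mrd r'\lesssim|J|\tau^{1/2}\;.
\]
All moments are equivalent in the second Wiener chaos.
\end{proof}

\section{Expectation of Wilson loops}\label{sec:exp}

Fix $D\ge1$, $\beta\in(0,\frac1{10}]$ and a finite set of irreducible representations. We consider families of at most $D$ arcs $\gamma_\alpha$ with $|\ddot\gamma_\alpha|\le D$, each carrying one of these representations $\rho_\alpha$, and we write $\lambda_\alpha=\lambda_{\rho_\alpha}$.

\begin{definition}
Set $\eta_\tau=\sqrt\tau\log(1/\tau)$. A family as above is \emph{$\delta$-separated} if $\omega(\eta_\tau)\le D\tau^\beta$ for all $\tau\le\delta$. We use the same term for a collection $\bl$ which can be cut into such a family.
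\end{definition}

A transverse collection is $1$-separated for suitable $D$ and $\beta$. Cutting every arc into a bounded number of pieces only changes $D$.

\begin{notation}\label{not:M}
Set $\zeta=1/(2q)$, and fix $\eps\in(0,1)$; the mollification scale does not appear again. We let $s>0$ be small, and we consider $u\in(0,1]$ and $T$ such that
\[
s\le T-u\le s^\eps\;.
\]
We set $M=2(T-u)^{-\zeta}$ and $\CE=\{\sr_u\le M\}\in\sA_u$. We write $O(w)$ for a random variable whose $L^p(\CE)$ norm is at most a constant times $w$, for every $p<\infty$. A quantity is \emph{negligible} if it is $O(s^N)$ for every $N$. Constants may depend on $\eps$, $D$, $\beta$ and the representations, but not on $s$, $u$, $T$, the arcs or the law of $X_0$.
\end{notation}

For small $s$, we have $T-u\le M^{-q}$, and $\P[\mfZ>M]$ is negligible. Outside an event of negligible probability, Lemmas~\ref{lem:restart} and~\ref{lem:flow} thus apply on $\CE$ throughout $[u,T]$. On the exceptional event, we set holonomies of undefined fields to zero. Note also that
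\begin{equation}\label{eq:Mtau}
M+\log(1/s)\lesssim\tau^{-\kappa}\qquad\text{for all }\tau\le T-u\;.
\end{equation}

\subsection{Short arcs}\label{sec:short}

We will integrate out only part of the noise. Let $\phi\colon\T^3\to[0,1]$ be a smooth function; constants may depend on $|\nabla\phi|_\infty$. After enlarging the probability space, we can write
\[
\xi=\phi\,\xi'+(1-\phi^2)^{1/2}\xi''\;,
\]
where $\xi'$, $\xi''$ are white noises and $X_0,\xi',\xi''$ are independent. Let $\sG_\tau$ be generated by $X_0$, $\xi''$ and the restriction of $\xi'$ to times before $T-\tau$. These $\sigma$-algebras increase as $\tau$ decreases, and $\sA_{T-\tau}\subset\sG_\tau$. For $\tau\le T-u$ we have $\CE\in\sG_\tau$, so conditioning on $\sG_\tau$ preserves bounds of the form $O(w)$.

For $\sigma\in[s/2,s]$ and $\tau\in[s/2,T-u]$, define the $\sG_\tau$-measurable fields
\[
\psi^\sigma_\tau=\int_{-1}^{T-\sigma}P_{T-r}\big(\xi_r-\one_{r>T-\tau}\,\phi\,\xi'_r\big)\mrd r\;,\qquad v_\tau=P_\tau Y_{T-\tau}+R_{T-\tau}\one_{\sr_{T-\tau}\le2M}\;.
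\]
For $\tau\le\sigma$ we have $\psi^\sigma_\tau=P_\sigma\Psi_{T-\sigma}$. Each $\psi^\sigma_r$ has the law of a field from Lemma~\ref{lem:Holder}, and $|v_\tau|_\infty\lesssim\mfZ\tau^{-\kappa}$. By \eqref{eq:Mtau}, for all $r$ and $\tau$,
\begin{equation}\label{eq:Holder}
\|\hol_J(\psi^\sigma_r+v_\tau)-1\|_p\lesssim\tau^{-\kappa}|J|^{1/2}\;.
\end{equation}

\begin{lemma}\label{lem:replace}
For every arc $\gamma$, all $\sigma\in[s/2,s]$, all $r$, and all $\tau'\le\tau\le2\tau'$ in $[s/2,T-u]$,
\begin{align}
\hol_\gamma(\CF_\sigma A_{T-\sigma})&=\hol_\gamma(P_\sigma\Psi_{T-\sigma}+v_\sigma)+O(s^{1/10})\;,\label{eq:rep1}\\
\hol_\gamma(\psi^\sigma_r+v_{\tau'})&=\hol_\gamma(\psi^\sigma_r+v_\tau)+O(\tau^{1/10})\;.\label{eq:rep2}
\end{align}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:flow}, the two fields in \eqref{eq:rep1} differ by $\sy^{T-\sigma}_\sigma$ plus a term bounded by a multiple of $M\sigma^{1/8}$. By Lemma~\ref{lem:restart}, those in \eqref{eq:rep2} differ by $P_{\tau'}Y_{T-\tau'}-P_\tau Y_{T-\tau}$ plus a term bounded by a multiple of $M\tau^{1/8}$. The bounded terms are removed by \eqref{eq:Duhamel}. The quadratic terms are removed by Lemma~\ref{lem:Young}, whose hypotheses follow from \eqref{eq:Holder}, the definition of $\mfZ$ and Lemma~\ref{lem:chaos}.
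\end{proof}

Now let $s\le\delta\le T-u$. Consider a $\delta$-separated family, and give each arc its own flow time $\sigma_\alpha\in[s/2,s]$. Define
\[
H=\bigotimes_\alpha\hol_{\gamma_\alpha}(\CF_{\sigma_\alpha}A_{T-\sigma_\alpha})\;,\qquad\sH(r,v)=\bigotimes_\alpha\hol_{\gamma_\alpha}(\psi^{\sigma_\alpha}_r+v)\;,\qquad\Lambda_\alpha=\lambda_\alpha\int_{\gamma_\alpha}\phi^2\;.
\]

\begin{lemma}\label{lem:step}
For $\tau\in[s,\delta]$ and $\tau'\in[\tau/2,\tau]$,
\[
\E[\sH(\tau',v_\tau)\,|\,\sG_\tau]=\prod_\alpha\Big(\frac{\tau'\vee\sigma_\alpha}\tau\Big)^{\Lambda_\alpha}\sH(\tau,v_\tau)+O(\tau^\beta)\;.
\]
\end{lemma}

\begin{proof}
As $r$ decreases from $\tau$ to $\tau'$, the fields $\psi^{\sigma_\alpha}_r$ are continuous $(\sG_r)$-martingales. Those with $\sigma_\alpha<r$ have the same increments, of covariance $C^\phi_r$, and the others are constant. By It\^o's formula, the drift of $\sH=\sH(r,v_\tau)$ is
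\begin{equation}\label{eq:drift}
\frac12\sum_{\alpha,\alpha'}\iint C^\phi_r\big(\gamma_\alpha(a),\gamma_{\alpha'}(b)\big)\,\dot\gamma_\alpha(a)\cdot\dot\gamma_{\alpha'}(b)\sum_l\sH^l_{\alpha,a;\alpha',b}\mrd a\mrd b\;.
\end{equation}
The sum is over arcs with flow time less than $r$. The matrix $\sH^l_{\alpha,a;\alpha',b}$ is obtained from $\sH$ by inserting $e_l$ at the point $a$ of $\gamma_\alpha$ and at the point $b$ of $\gamma_{\alpha'}$. It is uniformly bounded.

For $\alpha\neq\alpha'$, points at distance more than $\eta_r$ contribute $O(r^N)$. By \eqref{eq:line}, the remaining points contribute at most a multiple of $\omega(\eta_r)/r\lesssim r^{\beta-1}$.

For $\alpha=\alpha'$, we use \eqref{eq:Holder} to move the two insertions next to each other, which gives
\[
\sum_l\sH^l_{\alpha,a;\alpha,b}=-c_{\rho_\alpha}\sH+O(\tau^{-\kappa}|a-b|^{1/2})\;.
\]
The error contributes $O(r^{-3/4-\kappa})$ to \eqref{eq:drift}. The integral of the Euclidean heat kernel at time $2r$ along a line through the origin is $(8\pi r)^{-1}$. Since $\phi$ and $\dot\gamma_\alpha$ are Lipschitz, it follows that
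\[
\iint C^\phi_r\big(\gamma_\alpha(a),\gamma_\alpha(b)\big)\,\dot\gamma_\alpha(a)\cdot\dot\gamma_\alpha(b)\mrd a\mrd b=\frac1{8\pi r}\int_{\gamma_\alpha}\phi^2+O(r^{-1/2})\;,
\]
where the error also accounts for the two ends of the arc.

The drift is therefore $-r^{-1}\sum_{\sigma_\alpha<r}\Lambda_\alpha\sH+O(r^{\beta-1})$. After multiplication by the bounded factor $\prod_\alpha(\tau/(r\vee\sigma_\alpha))^{\Lambda_\alpha}$, the process $\sH$ becomes a martingale up to a drift $O(r^{\beta-1})$. The claim follows.
\end{proof}

\begin{lemma}\label{lem:short}
One has
\begin{equation}\label{eq:first}
\E[H\,|\,\sG_s]=\prod_\alpha(\sigma_\alpha/s)^{\Lambda_\alpha}\,\sH(s,v_s)+O(s^\beta)\;.
\end{equation}
If moreover $\bar\Lambda=\sum_\alpha\Lambda_\alpha\le\beta/2$, then
\begin{equation}\label{eq:decay}
\E[H\,|\,\sG_\delta]=O\big((s/\delta)^{\bar\Lambda}\big)\;.
\end{equation}
\end{lemma}

\begin{proof}
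By Lemma~\ref{lem:replace}, $H=\sH(s/2,v_s)+O(s^{1/10})$. Lemma~\ref{lem:step} with $\tau=s$ and $\tau'=s/2$ gives \eqref{eq:first}.

Let $\tau_i=(2^is)\wedge\delta$, stopping at the first $i$ with $\tau_i=\delta$, and let $\sH_i=\sH(\tau_i,v_{\tau_i})$. By \eqref{eq:rep2} and Lemma~\ref{lem:step},
\[
\E[\sH_i\,|\,\sG_{\tau_{i+1}}]=(\tau_i/\tau_{i+1})^{\bar\Lambda}\sH_{i+1}+O(\tau_{i+1}^\beta)\;.
\]
Iterating, we find that $\E[H\,|\,\sG_\delta]$ is of order $(s/\delta)^{\bar\Lambda}+\sum_i(s/\tau_i)^{\bar\Lambda}\tau_i^\beta$. As $\bar\Lambda\le\beta/2$, the sum is bounded by a multiple of its last term.
\end{proof}

\subsection{Loops of arbitrary length}\label{sec:long}

For $\bl=(\ell_i,\rho_i)_{i\le n}$ and $\bs\in[s/2,s]^n$, set
\[
\W_{T,\bs}=\prod_{i=1}^n\W^{\sigma_i}_{\ell_i,\rho_i}(A_{T-\sigma_i})\;.
\]
All our results rest on the following estimate. It improves on the trivial bound $s^{-\Lambda}$, with no restriction on $\Lambda$.

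\begin{proposition}\label{prop:key}
Let $s\le\delta\le T-u$ and let $\bl$ be $\delta$-separated. Let $\Theta$ be $\sA_{T-\delta}$-measurable with $|\Theta|\le\one_\CE$. Then, for all $\bs,\bs'\in[s/2,s]^n$,
\[
\big|\E\big[\Theta\,(\W_{T,\bs}-\W_{T,\bs'})\big]\big|\lesssim s^{\beta/2}\delta^{-\Lambda}\;.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to one arc.} An arc spends a length at most $4h$ in any set of diameter $2h$. We can thus fix $h>0$, with $1/h$ an integer, such that the parts of the arcs in any such set have total length at most $\beta/4$ when weighted by $\lambda_\alpha$. Next fix $\eta\le h/30$ such that $648\Lambda\eta/h\le\beta/4$. Both constants can be chosen to depend only on $D$, $\beta$ and the representations. Subdivide the arcs so that each has length at most $\eta$.

Up to a negligible error,
\[
\W_{T,\bs}=\prod_\alpha\sigma_\alpha^{-\lambda_\alpha|\gamma_\alpha|}\;\mathsf T\Big(\bigotimes_\alpha\hol_{\gamma_\alpha}(\CF_{\sigma_\alpha}A_{T-\sigma_\alpha})\Big)\;,
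\]
where $\mathsf T$ is a bounded linear functional which multiplies the matrices along each loop and takes traces. The right-hand side makes sense if every arc has its own flow time. Changing these one at a time, we may assume that $\bs$ and $\bs'$ differ only on one arc $\gamma_0$.

\emph{Step 2: choice of $\phi$.} Tile $\T^3$ by half-open cubes of side $h$. Let $\phi$ vanish within distance $3\eta$ of their faces and equal $1$ at distance at least $4\eta$ from them, and translate the tiling and $\phi$ by a uniformly random vector. The mean of $\Lambda-\sum_\alpha\Lambda_\alpha$ is at most $24\Lambda\eta/h$. With probability $\frac1{27}$, the starting point of $\gamma_0$ is at distance at least $h/3$ from all faces. We can therefore fix a translation for which
\begin{equation}\label{eq:phi}
\phi=1\text{ within distance $\eta$ of }\gamma_0\;,\qquad\sum_\alpha\Lambda_\alpha\ge\Lambda-\beta/4\;.
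\end{equation}
Assign each arc to the cube $Q$ which contains its starting point, and let $Q_0$ be the cube of $\gamma_0$. Let $H_Q$ be the tensor product of the holonomies assigned to $Q$, with flow times $\bs$, and let $\Lambda_Q$ be the sum of the corresponding $\Lambda_\alpha$. Let $H'_{Q_0}$ be defined with $\bs'$ instead. By the choice of $h$, every $\Lambda_Q$ is at most $\beta/4$. Hence
\begin{equation}\label{eq:total}
\sum_{Q\neq Q_0}\Lambda_Q\ge\Lambda-\beta/2\;.
\end{equation}
Set $\tilde H_Q=H_Q$ for $Q\neq Q_0$, and
\[
\tilde H_{Q_0}=(\sigma_0/s)^{-\lambda_0|\gamma_0|}H_{Q_0}-(\sigma_0'/s)^{-\lambda_0|\gamma_0|}H'_{Q_0}\;.
\]
Up to a negligible error, $\W_{T,\bs}-\W_{T,\bs'}$ equals $\mathsf T(\bigotimes_Q\tilde H_Q)$ times a deterministic factor of order $s^{-\Lambda}$.

\emph{Step 3: factorisation.} We claim that, up to a negligible error,
\begin{equation}\label{eq:factor}
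\E\Big[\bigotimes_Q\tilde H_Q\,\Big|\,\sG_\delta\Big]=\bigotimes_Q\E[\tilde H_Q\,|\,\sG_\delta]\;.
\end{equation}
The restrictions $\xi'_Q$ of $\xi'$ to $(T-\delta,\infty)\times Q$ are independent of each other and of $\sG_\delta$. For each $Q$, let $\bar H_Q$ be the value taken by $\tilde H_Q$ when all $\xi'_{Q'}$ with $Q'\neq Q$ are replaced by independent copies, using new copies for each $Q$. The $\bar H_Q$ are conditionally independent given $\sG_\delta$, and each has the same conditional law as $\tilde H_Q$. So \eqref{eq:factor} is exact with $\bar H_Q$ on the left-hand side.

Let $S$ be the union of the arcs assigned to $Q$. It lies within distance $\eta$ of $Q$, and thus at distance at least $2\eta$ from $\supp\phi\setminus Q$. The modified noise therefore satisfies \eqref{eq:agree}. Lemma~\ref{lem:locF}, applied on the interval $[u,T]$ of length at most $s^\eps$, shows that $\tilde H_Q-\bar H_Q$ is negligible. This proves the claim.

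\emph{Step 4: the factors.} For $Q\neq Q_0$, \eqref{eq:decay} gives $\E[\tilde H_Q\,|\,\sG_\delta]=O((s/\delta)^{\Lambda_Q})$. For $Q_0$, we apply \eqref{eq:first} to $H_{Q_0}$ and to $H'_{Q_0}$. By \eqref{eq:phi}, the exponent $\Lambda_\alpha$ of the arc $\gamma_0$ is $\lambda_0|\gamma_0|$, so the scalar prefactors of the two terms in $\tilde H_{Q_0}$ coincide. The two matrices $\sH(s,v_s)$ differ only through $\psi^{\sigma_0}_s-\psi^{\sigma'_0}_s$ along $\gamma_0$. This field is an integral of $(1-\phi^2)^{1/2}\xi''$ against heat kernels $p_r$ with $r\le s$, so it is negligible on $\gamma_0$ by \eqref{eq:phi}. Hence $\E[\tilde H_{Q_0}\,|\,\sG_s]=O(s^\beta)$, and the same bound holds given $\sG_\delta\subset\sG_s$.

Finally, $\Theta$ is $\sG_\delta$-measurable and the number of cubes is bounded. By \eqref{eq:factor}, H\"older's inequality and \eqref{eq:total}, the quantity to be estimated is at most a multiple of
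\[
s^{-\Lambda}\,s^\beta\,(s/\delta)^{\Lambda-\beta/2}\le s^{\beta/2}\delta^{-\Lambda}\;.\qedhere
\]
\end{proof}

\section{Finishing the proofs}\label{sec:finish}

\subsection{Correlation functions}

We return to the setting of Section~\ref{sec:main}, and constants may now depend on $t$ and $k$. Let $\Omega_{k,j}\in\sA_{t-2^{-j}}$ be defined as in \eqref{eq:Omega}, but with the conditions imposed only for indices between $k$ and $j$.

\begin{lemma}\label{lem:Omega}
One has $\P[\Omega_{k,j}\setminus\Omega_k]\lesssim2^{-jN}$. Moreover, $\bigcup_k\Omega_k=\{t<T^*\}$ up to a null set.
\end{lemma}

\begin{proof}
Let $j$ be large and $M=2^{\zeta j}$, so that $M^{-q}>2^{-j}$. On $\Omega_{k,j}\cap\{\mfZ\le M\}$, Lemma~\ref{lem:restart} gives $T^*>t$, and $\sr\le M+1\le2^{\zeta(j+1)}$ on $[t-2^{-j},t]$. This event is thus contained in $\Omega_k\cap\{t<T^*\}$. As $\P[\mfZ>M]\lesssim M^{-N}$, we obtain the first claim and one inclusion. For the other, note that $\sr$ is bounded near $t$ if $t<T^*$.
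\end{proof}

\begin{lemma}\label{lem:key}
Let $s$ be small, $s\le\delta\le1$ and $T\in[t,t+s]$. Let $\bl$ be $\delta$-separated, and let $\Theta$ be $\sA_{t-\delta}$-measurable with $|\Theta|\le1$. Then, for $\bs,\bs'\in[s/2,s]^n$,
\[
\big|\E\big[\Theta\one_{\Omega_k}(\W_{T,\bs}-\W_{T,\bs'})\big]\big|\lesssim s^{\beta/3}\delta^{-\Lambda}\;.
\]
\end{lemma}

\begin{proof}
Choose $\eps$ with $\eps\Lambda\le\beta/6$, then $j$ with $s^\eps/4<2^{-j}\le s^\eps/2$, and set $u=t-2^{-j}$. Notation~\ref{not:M} applies, and $\Omega_{k,j}\subset\CE$. By Lemma~\ref{lem:Omega}, replacing $\Omega_k$ by $\Omega_{k,j}$ causes a negligible error. Now apply Proposition~\ref{prop:key} to $\Theta\one_{\Omega_{k,j}}$ with $\delta\wedge2^{-j}$ in place of $\delta$, and note that $(\delta\wedge2^{-j})^{-\Lambda}\lesssim\delta^{-\Lambda}s^{-\beta/6}$.
\end{proof}

These estimates vary the flow time and the time of the dynamic together. The next lemma converts them into convergence at the fixed time $t$. It covers two cases. In the first, $w(t',s)=\E[\Theta\one_{\Omega_k}\W^s_{\bl}(A_{t'})]$ and $\|\cdot\|$ is the modulus. In the second, $w(t',s)=\int\varphi(y)\W^s_{\ell+y,\rho}(A_{t'})\mrd y$ and $\|\cdot\|$ is the norm of $L^p(\Omega_k)$.

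\begin{lemma}\label{lem:shift}
Suppose that there exists $b>0$ such that, for all small $\tau$, all $T\in[t,t+\tau]$ and all $\sigma,\sigma'\in[\tau/2,\tau]$,
\begin{equation}\label{eq:Cauchy}
\|w(T-\sigma,\sigma)-w(T-\sigma',\sigma')\|\lesssim\tau^b\;.
\end{equation}
Then $w(t-s,s)$ and $w(t,s)$ converge to the same limit as $s\downarrow0$, at a polynomial rate.
\end{lemma}

\begin{proof}
Summing \eqref{eq:Cauchy} over dyadic scales with $T=t$ shows that $w(t-\tau,\tau)$ converges with error of order $\tau^b$. Summing it with $T=t+s$ gives
\[
\|w(t,s)-w(t-\tau,\tau+s)\|\lesssim\tau^b\qquad\text{for }s\le\tau\;.
\]
Let $\tau=2^{-j}$ be small and $M=\tau^{-\zeta}$. On $\Omega_k\cap\{\mfZ\le M\}$, Lemma~\ref{lem:flow} and the mild form of the flow give $|\CF_{\tau+s}A_{t-\tau}-\CF_\tau A_{t-\tau}|_\infty\lesssim s^{1/2}\tau^{-1}$. Let $\Lambda$ denote $\Lambda(\bl)$ in the first case and $\lambda_\rho L$ in the second. By \eqref{eq:Duhamel},
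\[
\|w(t-\tau,\tau+s)-w(t-\tau,\tau)\|\lesssim s^{1/2}\tau^{-\Lambda-1}+\tau^N\;.
\]
We conclude by taking $\tau\asymp s^{1/(2\Lambda+4)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Lemma~\ref{lem:key} gives \eqref{eq:Cauchy}, so (i) follows from Lemma~\ref{lem:shift}. Note that the convergence is uniform over collections which are $1$-separated with the same $D$ and $\beta$.

For (ii), we sum Lemma~\ref{lem:key} with $T=t$ over the scales $s=2^{-i}\delta$. For small $\delta$, and uniformly over $\sA_{t-\delta}$-measurable $\Theta$ with $|\Theta|\le1$, this gives
\begin{equation}\label{eq:cond}
\langle\W_{\bl},\Theta\rangle_k=\delta^{-\Lambda}\Big\{\E\big[\Theta\one_{\Omega_k}W^\delta_{\bl}(A_{t-\delta})\big]+O(\delta^{\beta/3})\Big\}\;.
\end{equation}
The upper bound follows. For the lower bound, take $\Theta$ to be the complex conjugate of $W^\delta_{\bl}(A_{t-\delta})$, divided by $\prod_i\dim\rho_i$. By Schur's lemma, each $\rho_i\otimes\bar\rho_i$ contains the trivial representation exactly once. Hence
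\[
|W^\delta_{\bl}|^2=1+\sum_{\bl'}W^\delta_{\bl'}\;,
\]
where the finitely many collections $\bl'$ consist of the same loops with other irreducible representations, and $\Lambda(\bl')>0$. By Lemma~\ref{lem:shift} applied to $\bl'$, we have $\E[\one_{\Omega_k}W^\delta_{\bl'}(A_{t-\delta})]=O(\delta^{\Lambda(\bl')})$. The bracket in \eqref{eq:cond} therefore tends to $\P[\Omega_k]/\prod_i\dim\rho_i>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inv}]
Choose $\eps$ with $\eps\Lambda\le\beta/4$. For small $s$, set $\delta=s^\eps$, $u=\delta^\zeta$, $T=u+\delta$ and $\Theta=\one_{\sr_u\le1/u}$. Then $\Theta\le\one_\CE$. By (a), the probabilities of $\{\Theta=0\}$ and $\{T^*\le T\}$ are negligible. By (b), for $\sigma\in[s/2,s]$, the integral $\mu(\W^\sigma_{\bl})$ thus equals $\E[\Theta\W^\sigma_{\bl}(A_{T-\sigma})]$ up to a negligible error. Proposition~\ref{prop:key} gives $|\mu(\W^\sigma_{\bl})-\mu(\W^s_{\bl})|\lesssim s^{\beta/4}$, which is summable over dyadic scales.
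\end{proof}

\subsection{Averages over loops}

Moments of $\W^s(\varphi)$ involve loops which may touch each other. We show that they rarely stay close for long. For $y,y'\in\supp\varphi$, let $\omega_{y,y'}(\eta)$ be the measure of the set of $a\in\R/\Z$ for which $(\ell+y)(a)$ is within distance $\eta$ of the loop $\ell+y'$.

\begin{lemma}\label{lem:contact}
For every $\nu<2(2m+1)$ there exists $\theta>0$ such that, uniformly in $y'\in\supp\varphi$ and small $\eta>0$,
\[
\big|\{y\in\supp\varphi:\omega_{y,y'}(\eta)>\eta^\theta\}\big|\lesssim\eta^\nu\;.
\]
\end{lemma}

\begin{proof}
Let $n=2m+1$. Call $(a_1,\dots,a_n)$ \emph{spread} if its mutual distances are at least $\eta^\theta/(4n)$. If $\omega_{y,y'}(\eta)>\eta^\theta$, then the spread tuples for which all $(\ell+y)(a_i)$ are within $\eta$ of $\ell+y'$ have measure at least $(\eta^\theta/2)^n$.

For a fixed spread tuple, the linear map $y\mapsto(y(a_i))_{i\le n}$ from $\mathcal T_m$ to $\R^{3n}$ has Jacobian proportional to $\prod_{i<j}|\sin\pi(a_i-a_j)|^3\gtrsim\eta^{2\theta n^2}$. The $\eta$-neighbourhood of $\ell+y'$ has volume of order $\eta^2$. The set of $y\in\supp\varphi$ for which all $n$ points lie in this neighbourhood thus has measure at most a multiple of $\eta^{2n-2\theta n^2}$. By Fubini's theorem, the claim holds with $\nu=2n-2\theta n^2-\theta n$.
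\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smear}]
By compactness of $\supp\varphi$, we can choose $\Lambda_0<\Lambda_1<2m+1$ such that $p\lambda_\rho|\ell+y|\le\Lambda_0$ on $\supp\varphi$. Also by compactness, a fixed partition of $\R/\Z$ cuts each of these loops into arcs with bounded curvature and overlap $O(\eta)$, uniformly in $y$. Take $\nu\in(2\Lambda_1,2(2m+1))$, and let $\theta$ be given by Lemma~\ref{lem:contact}.

For $\mathbf y\in(\supp\varphi)^p$, let $\delta(\mathbf y)$ be the largest dyadic number at most $\frac18$ such that $\omega_{y_i,y_j}(\eta_\tau)\le\eta_\tau^\theta$ for all $i\neq j$ and all dyadic $\tau\le\delta(\mathbf y)$. We set $\delta(\mathbf y)=0$ if there is none. The loops $\ell+y_1,\dots,\ell+y_p$ are then $\delta(\mathbf y)$-separated, with $\beta=\frac\theta3\wedge\frac1{10}$ and a fixed $D$. A union bound gives
\[
|\{\mathbf y:\delta(\mathbf y)<\delta\}|\lesssim\delta^{\Lambda_1}\;.
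\]

We now verify \eqref{eq:Cauchy}. The $p$-th power of its left-hand side is the integral, against a bounded function of $\mathbf y$, of
\[
\E\Big[\one_{\Omega_k}\prod_{i=1}^p\big\{\W^\sigma_{\ell+y_i,\rho_i}(A_{T-\sigma})-\W^{\sigma'}_{\ell+y_i,\rho_i}(A_{T-\sigma'})\big\}\Big]\;,
\]
where half of the $\rho_i$ equal $\rho$ and half equal $\bar\rho$. Expanding all factors but the first, we obtain $2^{p-1}$ terms of the form treated in Lemma~\ref{lem:key}. We use that lemma when $\delta(\mathbf y)\ge\tau$, and the trivial bound otherwise. The integral is thus at most a multiple of
\[
\tau^{\beta/3}\int\delta(\mathbf y)^{-\Lambda_0}\mrd\mathbf y+\tau^{-\Lambda_0}|\{\delta(\mathbf y)<\tau\}|\lesssim\tau^{\beta/3}+\tau^{\Lambda_1-\Lambda_0}\;.
\]
Lemma~\ref{lem:shift} gives convergence in $L^p(\Omega_k)$. The other two modes of convergence follow from Lemma~\ref{lem:Omega} and the Borel--Cantelli lemma.

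For the last claim, the convergence in Theorem~\ref{thm:corr}(i) is locally uniform in $y\in U$. Hence $y\mapsto\langle\W_{\ell+y,\rho},\Theta\rangle_k$ is continuous, and
\[
\E[\Theta\one_{\Omega_k}\W(\varphi)]=\int\varphi(y)\langle\W_{\ell+y,\rho},\Theta\rangle_k\mrd y\;.
\]
Suppose that $\W(\varphi)$ is constant on $\Omega_k$ for all $\varphi$ supported in some open set. For $y$ in this set and every admissible $\Theta$, we then have $\langle\W_{\ell+y,\rho},\Theta\rangle_k=\langle\W_{\ell+y,\rho},1\rangle_k\,\E[\Theta\,|\,\Omega_k]$. This is bounded over $|\Theta|\le1$, which contradicts Theorem~\ref{thm:corr}(ii).
\end{proof}

\subsection{Coulomb's law}

\begin{proof}[Proof of Theorem~\ref{thm:Coulomb}]
Set $\sigma=s\vee(d^2/\log^4(1/d))$ and $T=t+s$. Then $d^2\lesssim\sigma\log^4(1/\sigma)$. Let $\bl$ consist of $(\ell_x,\rho)$ and $(\ell_{x'},\bar\rho)$. If $\sigma>s$, then $\eta_\tau<d$ for all $\tau\le\sigma$, so $\bl$ is $\sigma$-separated with $\beta=\frac1{10}$. Summing Lemma~\ref{lem:key} over the scales between $s$ and $\sigma$, we see that the left-hand side of \eqref{eq:Coulomb} equals
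\[
\sigma^{-2\lambda}\big\{\E[\one_{\Omega_k}W^\sigma_{\bl}(A_{T-\sigma})]+O(\sigma^{1/30})\big\}\;.
\]
This holds trivially if $\sigma=s$. We will show that, for some $b>0$,
\begin{equation}\label{eq:twolines}
\E[\one_{\Omega_k}W^\sigma_{\bl}(A_{T-\sigma})]=\P[\Omega_k]\,e^{-2\lambda\Ein(d^2/8\sigma)}+O(\sigma^b)\;.
\end{equation}
The exponential is bounded below by a multiple of $\log^{-8\lambda}(1/\sigma)$, so the errors are also small in relative terms. If $\sigma>s$, then by \eqref{eq:Ein} we can replace $\sigma$ by $s$ in $\sigma^{-2\lambda}e^{-2\lambda\Ein(d^2/8\sigma)}$ with relative error $O(d^N)$. Thus \eqref{eq:twolines} implies \eqref{eq:Coulomb}, with a smaller $b$.

To prove \eqref{eq:twolines}, set $\bar\tau=\sigma^{1/4}$ and $u=t-2^{-j}$, where $\bar\tau\le2^{-j}<2\bar\tau$. We use Section~\ref{sec:short} with $\sigma$ in place of $s$, with $\eps=\frac15$ and with $\phi=1$. Then $\psi^\sigma_r=P_r\Psi_{T-r}$ for $r\ge\sigma$. By Lemma~\ref{lem:Omega}, we may replace $\Omega_k$ by $\Omega_{k,j}$, which belongs to $\sG_{\bar\tau}$ and is contained in $\CE$.

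The two loops interact, so we transport along both at once. For a $1$-form $B$, let
\[
\mathbf b[B](a)=\rho\big(B_1(a,x)\big)\otimes1+1\otimes\bar\rho\big(B_1(a,x')\big)\;.
\]
Let $\mathsf C=-\sum_l(\rho(e_l)\otimes1+1\otimes\bar\rho(e_l))^2\ge0$ be the Casimir operator of $\rho\otimes\bar\rho$. For $r\in[\sigma,\bar\tau]$, define
\[
V_r=-\int_\sigma^r\Big\{2c_\rho\big(1-e^{-d^2/8w}\big)+e^{-d^2/8w}\,\mathsf C\Big\}\frac{\mathrm dw}{16\pi w}\;,\qquad\sH(r,v)=\hol_{[0,1]}\big(\mathbf b[\psi^\sigma_r+v]+V_r\big)\;.
\]
The matrix $V_r$ is Hermitian and non-positive, with norm $O(\log(1/\sigma))$. The functions $\mathbf b[\psi^\sigma_r+v_\tau]+V_r$ are therefore dissipative and satisfy \eqref{eq:Holder}. In particular, the proof of \eqref{eq:rep2} applies to $\sH$. By \eqref{eq:rep1},
\[
W^\sigma_{\bl}(A_{T-\sigma})=\Tr\sH(\sigma,v_\sigma)+O(\sigma^{1/10})\;.
\]

Let $r$ decrease within $[\tau/2,\tau]$, and apply It\^o's formula to $\sH(r,v_\tau)$. As in Lemma~\ref{lem:step}, we use \eqref{eq:Holder} to bring the two insertions together, at a cost $O(r^{-3/4-\kappa})$; pairs of points near opposite ends of $[0,1]$ contribute only $O(r^{-1/2})$. The integral of $p_{2r}$ along a line at distance $d$ from the origin is $(8\pi r)^{-1}e^{-d^2/8r}+O(1)$. The It\^o drift is therefore, up to these errors, the insertion along $[0,1]$ of
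\[
\frac1{16\pi r}\Big\{-2c_\rho+2e^{-d^2/8r}\sum_l\rho(e_l)\otimes\bar\rho(e_l)\Big\}=\partial_rV_r\;,
\]
where we used $2\sum_l\rho(e_l)\otimes\bar\rho(e_l)=2c_\rho-\mathsf C$. This cancels the drift which comes from the dependence of $V_r$ on the decreasing parameter $r$. Summing over dyadic $\tau$, and using \eqref{eq:rep2} at each step, we obtain
\[
\E[\sH(\sigma,v_\sigma)\,|\,\sG_{\bar\tau}]=\sH(\bar\tau,v_{\bar\tau})+O(\bar\tau^{1/10})\;.
\]

The field $B=\psi^\sigma_{\bar\tau}+v_{\bar\tau}$ is nearly the same on the two loops, since
\[
\sup_a|B(a,x)-B(a,x')|\lesssim\mfZ\,d\,\bar\tau^{-3/4-\kappa}+Md^{1/4}=O(\sigma^{1/10})\;.
\]
Moreover, $V_{\bar\tau}$ commutes with $\rho\otimes\bar\rho$. Hence
\[
\sH(\bar\tau,v_{\bar\tau})=(\rho\otimes\bar\rho)\big(\hol(B,\ell_x)\big)\,e^{V_{\bar\tau}}+O(\sigma^{1/10})\;.
\]
The kernel of $\mathsf C$ is the line of $G$-invariant vectors. On this line, the first factor is $1$ and $V_{\bar\tau}=-2\lambda\Ein(d^2/8\sigma)+O(d^2/\bar\tau)$. On its orthogonal complement, $\mathsf C$ is bounded below by a positive constant. As $e^{-d^2/8w}\ge\frac12$ for $w\in[\sigma^{1/2},\bar\tau]$, the norm of $e^{V_{\bar\tau}}$ there is at most a positive power of $\sigma$. Taking the trace proves \eqref{eq:twolines}.

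It remains to prove the last statement. If $c_\rho<8\pi$, that is $2\lambda<1$, we apply Theorem~\ref{thm:smear} with $m=0$, $p=2$ and $L$ slightly larger than $1$. Suppose that $2\lambda\ge1$, and write the squared norm as a double integral over $x$ and $x'$. For small fixed $d_0$, the pairs with $d\ge d_0$ contribute a bounded amount, by the uniform convergence in Theorem~\ref{thm:corr}(i). For $d<d_0$, the real part of \eqref{eq:Coulomb} is bounded below by a multiple of $(s+d^2)^{-2\lambda}$. The autocorrelation of $\varphi$ is continuous and positive at $0$, and
\[
\int_{|z|<d_0}(s+|z|^2)^{-2\lambda}\mrd z\to\infty\qquad\text{as }s\downarrow0\;,
\]
where $z$ ranges over $\R^2$. The norm therefore tends to infinity.
\end{proof}

\appendix
\section{Symbolic index}

\begin{center}
\begin{tabular}{lll}
\toprule
Symbol & Meaning & Section\\
\midrule
$\CF_s$ & DeTurck--YM heat flow & \ref{sec:setup}\\
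$W^s$, $\W^s$ & Regularised and renormalised Wilson loops & \ref{sec:setup}\\
$\lambda_\rho$, $\Lambda$ & Exponents $c_\rho/16\pi$ and $\sum_i\lambda_{\rho_i}|\ell_i|$ & \ref{sec:setup}\\
$\Psi$, $Y$, $R$ & Gaussian, quadratic and H\"older parts of $X$ & \ref{sec:setup}\\
$\sr_t$ & $\CC^{1/4}$ norm of $R_t$ & \ref{sec:setup}\\
$\omega(\eta)$ & Overlap of a family of arcs & \ref{sec:setup}\\
$\Omega_k$ & Events increasing to $\{t<T^*\}$ & \ref{sec:main}\\
$\sy^t_s$ & Quadratic term in the expansion of the flow & \ref{sec:SPDE}\\
$\mfZ$ & Size of the stochastic data & \ref{sec:SPDE}\\
$\sG_\tau$, $\psi^\sigma_\tau$, $v_\tau$ & Filtration and fields at scale $\tau$ & \ref{sec:short}\\
\bottomrule
\end{tabular}
\end{center}

\begin{thebibliography}{CCHS24}

\bibitem[Bav26]{Bav} G.~Baverez. Non-Abelian multiplicative chaos on the circle. arXiv:2607.18824.

\bibitem[BCCH21]{BCCH} Y.~Bruned, A.~Chandra, I.~Chevyrev and M.~Hairer. Renormalising SPDEs in regularity structures. \emph{J. Eur. Math. Soc.} \textbf{23} (2021).

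\bibitem[BCHZ26]{BCHZ} B.~Bringmann, S.~Cao, M.~Hairer and W.~Zhao. Construction of the 2D non-Abelian Yang--Mills--Higgs measure via stochastic quantisation. arXiv:2611.03640.

\bibitem[BHZ19]{BHZ} Y.~Bruned, M.~Hairer and L.~Zambotti. Algebraic renormalisation of regularity structures. \emph{Invent. Math.} \textbf{215} (2019).

\bibitem[BNS81]{BNS81} R.~A. Brandt, F.~Neri and M.~Sato. Renormalization of loop functions for all loops. \emph{Phys. Rev. D} \textbf{24} (1981).

\bibitem[CC23]{CC23} S.~Cao and S.~Chatterjee. The Yang--Mills heat flow with random distributional initial data. \emph{Comm. Partial Differential Equations} \textbf{48} (2023).

\bibitem[CC24]{CC24} S.~Cao and S.~Chatterjee. A state space for 3D Euclidean Yang--Mills theories. \emph{Comm. Math. Phys.} \textbf{405} (2024).

\bibitem[CCHS22]{CCHS2} A.~Chandra, I.~Chevyrev, M.~Hairer and H.~Shen. Langevin dynamic for the 2D Yang--Mills measure. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{136} (2022).

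\bibitem[CCHS24]{CCHS3} A.~Chandra, I.~Chevyrev, M.~Hairer and H.~Shen. Stochastic quantisation of Yang--Mills--Higgs in 3D. \emph{Invent. Math.} \textbf{237} (2024).

\bibitem[CG13]{CG13} N.~Charalambous and L.~Gross. The Yang--Mills heat semigroup on three-manifolds with boundary. \emph{Comm. Math. Phys.} \textbf{317} (2013).

\bibitem[CH16]{CH16} A.~Chandra and M.~Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.

\bibitem[Cha19]{Cha19} S.~Chatterjee. Yang--Mills for probabilists. In \emph{Probability and Analysis in Interacting Physical Systems}. Springer, 2019.

\bibitem[CS24]{CSh} S.~Cao and S.~Sheffield. Fractional Gaussian forms and gauge theory: an overview. arXiv:2406.19321.

\bibitem[CS26]{CS} I.~Chevyrev and H.~Shen. Uniqueness of gauge covariant renormalisation of stochastic 3D Yang--Mills--Higgs. \emph{Arch. Ration. Mech. Anal.} \textbf{250} (2026), Paper 11. arXiv:2503.03060.

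\bibitem[DV80]{DV80} V.~S. Dotsenko and S.~N. Vergeles. Renormalizability of phase factors in non-Abelian gauge theory. \emph{Nuclear Phys. B} \textbf{169} (1980).

\bibitem[Hai14]{Hai14} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} \textbf{198} (2014).

\bibitem[JSW20]{JSW} J.~Junnila, E.~Saksman and C.~Webb. Imaginary multiplicative chaos: moments, regularity and connections to the Ising model. \emph{Ann. Appl. Probab.} \textbf{30} (2020).

\bibitem[LRV15]{LRV} H.~Lacoin, R.~Rhodes and V.~Vargas. Complex Gaussian multiplicative chaos. \emph{Comm. Math. Phys.} \textbf{337} (2015).

\bibitem[L\"us10]{Lus10} M.~L\"uscher. Properties and uses of the Wilson flow in lattice QCD. \emph{J. High Energy Phys.} (2010), no.~8, 071.

\bibitem[NN06]{NN06} R.~Narayanan and H.~Neuberger. Infinite $N$ phase transitions in continuum Wilson loop operators. \emph{J. High Energy Phys.} (2006), no.~3, 064.

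\bibitem[Pol80]{Pol80} A.~M. Polyakov. Gauge fields as rings of glue. \emph{Nuclear Phys. B} \textbf{164} (1980).

\bibitem[Pol84]{Pol84} J.~Polchinski. Renormalization and effective Lagrangians. \emph{Nuclear Phys. B} \textbf{231} (1984).

\bibitem[R{\aa}d92]{Rad} J.~R{\aa}de. On the Yang--Mills heat equation in two and three dimensions. \emph{J. Reine Angew. Math.} \textbf{431} (1992).

\bibitem[Sei82]{Sei82} E.~Seiler. \emph{Gauge Theories as a Problem of Constructive Quantum Field Theory and Statistical Mechanics}. Lecture Notes in Physics 159. Springer, 1982.

\end{thebibliography}

\end{document}
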